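\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ident}{\mathbf 1}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{pro}[teo]{Proposition}
\newtheorem{defn}[teo]{Definition}
\theoremstyle{definition}
\newtheorem{exm}{Example}
\numberwithin{equation}{section}

\title{Strong survival and invariant measures\\ for the contact process on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the contact process on an arbitrary quasi-transitive graph of exponential growth. We prove that there is no strong survival at the strong critical value, and that the complete convergence theorem holds above it. We characterize strong survival by a finite condition involving the growth rate of the graph, and also by the expected overlap of two independent copies of the process. On every nonamenable unimodular quasi-transitive graph, hence on every nonamenable Cayley graph, we show that the number of extremal invariant measures is one, continuum or two, according to whether the process dies out, survives only weakly or survives strongly. This extends to all these graphs the picture known for homogeneous trees.
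\end{abstract}

\section{Introduction}\label{sec:intro}

Many stochastic models which have a single threshold on $\Z^d$ have two on a homogeneous tree. It is a long-standing program to find out which features of the tree are shared by all graphs with enough symmetry and expansion (see the survey \cite{Lyons00}). For the branching random walk (BRW) much of this program has been carried out \cite{PS,Stacey03,BZ}. The contact process is harder, because its particles interact.

The contact process with parameter $\lambda>0$ on a graph $X$ is a Markov process $\eta_t\subseteq X$, the set of infected vertices, with transitions
\[
\begin{split}
\eta\to\eta\setminus\{x\} &\qquad\text{at rate }1,\\
\eta\to\eta\cup\{x\} &\qquad\text{at rate }\lambda\,|\{y\in\eta: y\sim x\}|.
\end{split}
\]
Starting from one infected vertex, we speak of
\begin{enumerate}[$(i)$]
\item \textit{weak} (global) \textit{survival} if, with positive probability, $\eta_t$ is never empty;
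\item \textit{strong} (local) \textit{survival} if, with positive probability, the initial vertex is infected at arbitrarily large times.
\end{enumerate}
The two thresholds are denoted by $\lambda_w\le\lambda_s$ (often written $\lambda_1\le\lambda_2$). The \textit{pure weak phase} is the set of parameters for which $(i)$ holds and $(ii)$ fails.

We address three questions. Is there strong survival at $\lambda_s$? Does strong survival imply \textit{complete convergence}, that is, convergence of the process, conditioned on survival, to the upper invariant measure? How many equilibria are there in the pure weak phase?

On $\Z^d$ there is no pure weak phase, and the first two questions were settled by Bezuidenhout and Grimmett \cite{BG}. On homogeneous trees the pure weak phase is nonempty (Pemantle \cite{Pem}; see \cite{Lig99} for the complete story). There Zhang \cite{Zhang} excluded strong survival at $\lambda_s$ and proved complete convergence above it; shorter arguments are in \cite{LS,SS98}. Huang \cite{Huang} excluded strong survival at $\lambda_s$ on periodic and Galton--Watson trees. Infinitely many extremal invariant measures in the pure weak phase of a homogeneous tree were constructed by Durrett and Schinazi \cite{DS} and by Liggett \cite{Lig96}. All these arguments on trees use the independence of disjoint branches.

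Less is known on general graphs. Salzano and Schonmann \cite{SS97} showed that, without symmetry, complete convergence may hold and fail on alternating intervals of $\lambda$. For transitive graphs they proved that strong survival leaves exactly two extremal invariant measures, which is weaker than complete convergence. Swart \cite{Swart} proved that the process dies out at $\lambda_w$ on nonamenable groups. To our knowledge the three questions above have remained open even for nonamenable Cayley graphs. For the BRW, in contrast, Bertacchi and Zucca \cite{BZ} proved on every multigraph of bounded degree that strong survival is equivalent to $\lambda M_s>1$, where $M_s$ is the growth rate of the number of closed paths. Their proof organizes the returns to the origin into a Galton--Watson process, which is not possible for the contact process.

We answer the first two questions on every quasi-transitive graph of exponential growth: there is no strong survival at $\lambda_s$, and complete convergence holds for all $\lambda>\lambda_s$ (Theorem~\ref{th:strong}). The same theorem gives two characterizations of strong survival, one of which is the exact counterpart of $\lambda M_s>1$. We answer the third question on every nonamenable unimodular quasi-transitive graph (Theorem~\ref{th:measures}). Together with Swart's theorem, this gives the following description on every nonamenable Cayley graph:
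\[
\begin{array}{ll}
\lambda\le\lambda_w: & \text{extinction, and one invariant measure;}\\
\lambda_w<\lambda\le\lambda_s: & \text{local extinction, and a continuum of extremal invariant measures;}\\
\lambda>\lambda_s: & \text{complete convergence, and two extremal invariant measures.}
\end{array}
\]
We do not study when the middle interval is nonempty, and our method does not cover subexponential growth.

Several ingredients have precedents. Sending the infection far away and back is the idea used on trees in \cite{LS,SS98}. Second moment bounds along random paths go back to an argument of Kesten reported in \cite{CD}; see also \cite{BPP}. The relation between growth and flows is due to Lyons \cite{Lyons95}, and Hutchcroft \cite{H16} compared the growth rate with minimal connection probabilities in percolation. We use Griffeath's approach \cite{Gri} to complete convergence, and a duality argument for extremality modeled on the voter model \cite{HL}. Lemma~\ref{lem:meet} is a relative of the non-intersection theorem for transient BRWs \cite{H20}. The two main new points are the following. On a graph of exponential growth, random geodesics separate beyond any given distance at an exponential rate which does not depend on that distance, and this replaces the independence of branches. Moreover a covariance estimate (Lemma~\ref{lem:cov}) turns a first moment, the expected overlap of two copies, into a lower bound on the return probability.

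Section~\ref{sec:def} contains the definitions and the construction of the random geodesics. In Section~\ref{sec:main} we prove the two main theorems and give examples. Section~\ref{sec:weighted} extends the results on $\lambda_s$ to non-symmetric infection rates, and Section~\ref{sec:open} lists some open questions.

\section{Basic definitions and preliminaries}\label{sec:def}

\subsection{Graphs}

Throughout, $X$ is an infinite, connected, locally finite graph, identified with its vertex set. We assume that it is \textit{quasi-transitive}: the automorphism group $\Aut(X)$ has finitely many orbits on $X$. It then has finitely many orbits on the ordered pairs at any given distance. We write $M$ for the maximal degree, $\rho$ for the distance, and $B(x,n)$ and $S(x,n)$ for balls and spheres. The symbol $\|\cdot\|$ is the $l^2$ norm, or the associated operator norm.

The sequence $V_n:=\max_x|S(x,n)|$ is submultiplicative. Hence the \textit{growth rate} $g:=\lim_n V_n^{1/n}$ exists and
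\begin{equation}\label{eq:growth}
V_n\ge g^n\qquad\text{for all }n.
\end{equation}
The graph has \textit{exponential growth} if $g>1$. This is the case for all nonamenable graphs, and for many amenable ones.

\begin{defn}\label{def:gap}
For $\varphi\in\Aut(X)$ and $f\in l^2(X)$ let $U_\varphi f:=f\circ\varphi^{-1}$. We say that $\Aut(X)$ has a spectral gap if $\|\sum_\varphi\mu(\varphi)U_\varphi\|<1$ for some finitely supported probability measure $\mu$ on $\Aut(X)$.
\end{defn}

For Cayley graphs of nonamenable groups this property is Kesten's theorem \cite{Kesten}. More generally it holds on every nonamenable unimodular quasi-transitive graph. Indeed, without a gap $l^2(X)$ contains almost invariant unit vectors. Their squares accumulate at an invariant mean on $X$, so the locally compact group $\Aut(X)$ is amenable. But a quasi-transitive graph is amenable if and only if its automorphism group is amenable and unimodular (\cite{SW,Salv}; see \cite[Section 3]{BLPS} for both facts).

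A spectral gap forces $g>1$, since otherwise the normalized indicators of a suitable sequence of balls are almost invariant.

\subsection{The contact process}

We use the graphical representation (see \cite[Part I]{Lig99}). Each vertex carries recovery marks at rate $1$, and each oriented edge carries arrows at rate $\lambda$. An \textit{infection path} moves forward in time, avoids recovery marks and may cross finitely many arrows. The set $\eta^A_t$ consists of the vertices $y$ such that an infection path joins $A\times\{0\}$ to $(y,t)$. We identify $x$ with $\{x\}$, and $\tilde\eta$ always denotes an independent copy of the process. Put
\[
p_t(A,B):=\pr(\eta_t^A\cap B\ne\emptyset),\qquad
\theta(A):=\pr(\eta_t^A\neq\emptyset\text{ for all }t).
\]
Time reversal gives the duality relations
\begin{equation}\label{eq:dual}
p_t(A,B)=p_t(B,A),\qquad
p_{t+s}(A,B)=\pr(\eta_t^A\cap\tilde\eta_s^B\ne\emptyset).
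\end{equation}
Also $p_{t+s}(x,z)\ge p_t(x,y)p_s(y,z)$, and $\sum_yp_t(x,y)\le e^{\lambda Mt}$ by comparison with the BRW.

The upper invariant measure $\bar\nu$ is the limit law of $\eta_t^X$. It satisfies $\bar\nu(\{\zeta:\zeta\cap B\neq\emptyset\})=\theta(B)$ for finite $B$. \textit{Complete convergence} means that, for every $A\subseteq X$, the law of $\eta^A_t$ converges weakly to $(1-\theta(A))\delta_\emptyset+\theta(A)\bar\nu$. By inclusion--exclusion this is equivalent to
\begin{equation}\label{eq:cc}
\lim_{t\to\infty}p_t(A,B)=\theta(A)\theta(B)\qquad\text{for all $A$ and all finite $B$.}
\end{equation}

We use L\'evy's zero--one law in the following form, where $(\cF_t)$ is the natural filtration and $E\in\cF_\infty$. If $\pr(E\mid\cF_t)\ge c>0$ on events $H_t\in\cF_t$, then $E$ occurs a.s.\ on the event that $H_t$ occurs for arbitrarily large rational $t$. Let $\cR^A$ be the event that every finite subset of $X$ is contained in $\eta_t^A$ at arbitrarily large times, and let $c_0:=\min_x\pr(\cR^x)$.

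\begin{lem}\label{lem:levy}
If there is strong survival, then $c_0>0$ and $\pr(\cR^A)=\theta(A)$ for all $A\subseteq X$. Otherwise, starting from any finite set, a.s.\ every vertex is eventually healthy; in particular $p_t(A,B)\to0$ for finite $A,B$.
\end{lem}

\begin{proof}
From any given vertex, any given finite set becomes entirely infected in one unit of time with positive probability. By L\'evy's law, $\cR^A$ therefore occurs a.s.\ on the event that some vertex is infected at arbitrarily large times. For the same reason the numbers $\pr(\cR^A)$, with $A$ finite and nonempty, are either all zero or all positive. In the first case we get the second statement. In the second case $c_0>0$ by quasi-transitivity. Then $\pr(\cR^A\mid\cF_t)\ge c_0$ on $\{\eta_t^A\neq\emptyset\}$, and L\'evy's law gives $\pr(\cR^A)=\theta(A)$.
\end{proof}

\subsection{Random geodesics}

The next lemma is a variant of the fact, proved for Cayley graphs in \cite{Lyons95}, that there is a geodesic spanning tree with branching number $g$.

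\begin{lem}\label{lem:flow}
There is a vertex $o$ such that, for every $N\geq1$, some random geodesic $\gamma=(\gamma_0,\ldots,\gamma_N)$ with $\gamma_0=o$ visits each $z\in X$ with probability at most $g^{-\rho(o,z)}$.
\end{lem}

\begin{proof}
Let $x_1,\ldots,x_q$ represent the orbits, and suppose that the statement fails for each $o=x_i$, with length $N_i$. In $B(x_i,N_i)$ keep the edges joining consecutive spheres, orient them away from $x_i$, and give each vertex $z$ capacity $g^{-\rho(x_i,z)}$. A flow of value $1$ from $x_i$ to $S(x_i,N_i)$ would be a convex combination of geodesics, and would yield the required random geodesic. So the maximal flow is less than $1$. By the max-flow min-cut theorem there are $c<1$ and sets $\Pi_i$ such that $\Pi_i$ meets every geodesic of length $N_i$ from $x_i$, and
\[
\sum_{z\in\Pi_i}g^{-\rho(x_i,z)}\le c .
\]
Let $F(r):=\max_x\sum_{y\in B(x,r)}g^{-\rho(x,y)}$. If $\rho(x_i,y)\ge N_i$, then $\rho(x_i,y)=\rho(x_i,z)+\rho(z,y)$ for some $z\in\Pi_i$. Hence $F(r)\le F(\max_iN_i)+cF(r)$, and $F$ is bounded. On the other hand \eqref{eq:growth} gives $qF(r)\ge\sum_{j=0}^rV_jg^{-j}\ge r+1$, a contradiction.
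\end{proof}

\section{Main results}\label{sec:main}

\subsection{The strong critical value}

Define
\[
\kappa_n:=\min_{\rho(x,y)=n}\ \sup_{t\in\{1,2,\ldots\}}p_t(x,y),
\qquad
b_t:=\max_x\sum_{y\in X}p_t(x,y)^2=\max_x\E\,|\eta_t^x\cap\tilde\eta_t^x| .
\]
Note that $b_t\le e^{\lambda Mt}$. For the BRW, with $p_t(x,y)$ replaced by the mean number of particles, $b_t$ has exponential rate $2(\lambda M_s-1)$. Thus condition (3) below corresponds to the criterion $\lambda M_s>1$ of \cite{BZ}.

\begin{teo}\label{th:strong}
Let $X$ be a quasi-transitive graph of exponential growth. For every $\lambda>0$ the following are equivalent.
\begin{enumerate}[(1)]
\item There is strong survival.
\item $\kappa_n>g^{-n/2}$ for some $n\ge1$.
\item $\limsup_{t\to\infty}b_t^{1/t}>1$.
\item There is weak survival and complete convergence holds.
\end{enumerate}
These conditions hold if and only if $\lambda>\lambda_s$. In particular, at $\lambda=\lambda_s$ the process dies out locally almost surely.
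\end{teo}

The proof rests on three statements. The first one converts strong survival, which carries no information on return times, into an estimate at deterministic times.

\begin{lem}\label{lem:kappa}
If $g>1$ and there is strong survival, then $\kappa_n>g^{-n/2}$ for some $n$.
\end{lem}

\begin{proof}
Choose $L$ with $(c_0/2)^2g^L>1$. Starting from $x$, any vertex $y$ is infected at some time with probability at least $c_0$. By quasi-transitivity there is an integer $\tau$ such that, whenever $\rho(x,y)=L$, this happens by time $\tau$ with probability at least $c_0/2$.

Let $\rho(x,y)=kL$. Applying the strong Markov property along a geodesic, we see that $y$ is infected by time $k\tau$ with probability at least $(c_0/2)^k$. It then stays infected until the next integer time with probability at least $e^{-1}$. Therefore
\[
\kappa_{kL}\ge\frac{(c_0/2)^k}{e\,k\tau},
\]
and $\kappa_{kL}^2\,g^{kL}\to\infty$ as $k\to\infty$.
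\end{proof}

\begin{pro}\label{pro:return}
Suppose that $\kappa_n>g^{-n/2}$. Let $o$ be as in Lemma~\ref{lem:flow} and $D_k:=B(o,kn)$. There is $C<\infty$ such that
\[
p_t(D_k,D_k)\ge1-Cg^{-kn}\qquad\text{for all }k\ge1,\ t\ge0 .
\]
\end{pro}

\begin{proof}
Fix $a$ with $g^{-n/2}<a<\kappa_n$. By quasi-transitivity there are integers $R$ and $\tau$ with the following property. For every ordered pair $(x,y)$ at distance $n$ there is $t(x,y)\in\{1,\ldots,\tau\}$ such that, with probability at least $a$, an infection path inside $B(x,R)\cap B(y,R)$ joins $(x,0)$ to $(y,t(x,y))$.

Fix $k$ and $t$. Given a geodesic $\gamma$ from $o$ of length $N:=n(k+\lceil t\rceil+1)$, put $x_i:=\gamma_{in}$. Define $u_k=v_k=0$ and
\[
u_{i+1}:=u_i+t(x_i,x_{i+1}),\qquad v_{i+1}:=v_i+t(x_{i+1},x_i).
\]
Let $J$ be the first index $i\ge k$ with $u_{i+1}+v_{i+1}>t$. Then $J\le k+t/2$ and $0\le t-u_J-v_J<2\tau$.

For $k\le i<J$, let $E_i$ be the event that there are infection paths inside $B(x_i,R)$
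\[
\text{from }(x_i,u_i)\text{ to }(x_{i+1},u_{i+1})
\quad\text{and}\quad
\text{from }(x_{i+1},t-v_{i+1})\text{ to }(x_i,t-v_i).
\]
Let $E_J$ be the event that $x_J$ has no recovery mark in $[u_J,t-v_J]$. All the time intervals involved have disjoint interiors. So the events $E_k,\ldots,E_J$ are independent, $\pr(E_i)\ge a^2$ for $i<J$, and $\pr(E_J)\ge e^{-2\tau}$. On $E(\gamma):=\bigcap_{i=k}^JE_i$ an infection path joins $(x_k,0)$ to $(x_k,t)$, and $x_k\in D_k$.

Now let $\gamma,\gamma'$ be independent copies of the random geodesic of Lemma~\ref{lem:flow}, independent of the graphical representation. Denote by $\mathbf E$ the average over $\gamma,\gamma'$ only, and set
\[
W:=\mathbf E\,\frac{\ident_{E(\gamma)}}{\pr(E(\gamma))},\qquad\text{so that}\qquad
\E W=1,\quad
\E W^2=\mathbf E\,\frac{\pr(E(\gamma)\cap E(\gamma'))}{\pr(E(\gamma))\,\pr(E(\gamma'))}.
\]
Call $j\in\{k,\ldots,J\}$ \textit{close} if $\gamma'$ visits $B(x_j,2R)$. If no index is close, then $E(\gamma)$ and $E(\gamma')$ depend on disjoint parts of the graph, and the last ratio equals $1$. If $j$ is the largest close index, then $\bigcap_{i>j}E_i$ is independent of $E(\gamma')$, and the ratio is at most
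\[
\prod_{i=k}^j\pr(E_i)^{-1}\le e^{2\tau}a^{-2(j-k+1)}.
\]
Every vertex of $B(x_j,2R)$ is at distance at least $jn-2R$ from $o$. Hence, given $\gamma$, the index $j$ is close with probability at most $C_1g^{-jn}$, where $C_1:=g^{2R}\max_x|B(x,2R)|$. Since $a^2g^n>1$,
\[
\E W^2\le1+C_1e^{2\tau}\sum_{j\ge k}a^{-2(j-k+1)}g^{-jn}=1+Cg^{-kn},
\]
with $C$ independent of $k$ and $t$. By the Cauchy--Schwarz inequality, $p_t(D_k,D_k)\ge\pr(W>0)\ge1/\E W^2\geq 1-Cg^{-kn}$.
\end{proof}

Observe that we have no control on $R$ and $\tau$, but they affect only the constant $C$. The third statement holds without any assumption on the growth.

\begin{lem}\label{lem:cov}
Let $x\in X$, $w_t:=p_t(x,\cdot)$ and $I(t):=\int_0^t\sqrt{b_s}\,ds$. Then
\begin{equation}\label{eq:second}
\sqrt{p_{2t}(x,x)}\ \ge\ \frac{\|w_t\|}{\|w_t\|+(1+\lambda M)I(t)} .
\end{equation}
Consequently, if there is no strong survival, then $\limsup_tb_t^{1/t}\le1$.
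\end{lem}

\begin{proof}
We prove \eqref{eq:second} for the process restricted to a finite subgraph containing $x$, keeping $b_s$ and $M$ equal to their values on $X$. The claim then follows by monotone convergence. So until \eqref{eq:second} is established, $\eta$, $p$ and $w$ refer to the finite subgraph, and $\|p_s(v,\cdot)\|\le\sqrt{b_s}$ for all $v$.

Let $\cL$ be the generator, $c(v,A)$ the flip rate of $v$ in the configuration $A$, and $\nabla_vf(A):=f(A\cup\{v\})-f(A\setminus\{v\})$. For $0\le s\le t$ put $f_s^y(A):=p_{t-s}(A,y)$. By duality,
\[
\nabla_vf_s^y(A)=\pr\big(\eta_{t-s}^y\cap(A\cup\{v\})=\{v\}\big).
\]
It follows that
\begin{equation}\label{eq:grad}
0\le\nabla_vf_s^y(A)\le p_{t-s}(v,y),\qquad\sum_{v\in A}\nabla_vf_s^y(A)\le f_s^y(A).
\end{equation}
Write $\eta_s=\eta_s^x$, and let $K(y,z)$ be the covariance of the indicators of $\{y\in\eta_t\}$ and $\{z\in\eta_t\}$. Differentiating $s\mapsto\E[f_s^y(\eta_s)f_s^z(\eta_s)]$ gives the usual formula
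\begin{equation}\label{eq:cov}
K(y,z)=\int_0^t\E\sum_vc(v,\eta_s)\,\nabla_vf_s^y(\eta_s)\,\nabla_vf_s^z(\eta_s)\,ds .
\end{equation}
By the second part of \eqref{eq:grad},
\[
\sum_vc(v,A)\nabla_vf^y_s(A)=\cL f^y_s(A)+2\sum_{v\in A}\nabla_vf^y_s(A)\le\cL f^y_s(A)+2f^y_s(A).
\]
At $A=\eta_s$ the right-hand side has expectation
\[
\partial_tw_t(y)+2w_t(y)\le w_t(y)+\lambda\sum_{v\sim y}w_t(v)=:q(y),
\]
which does not depend on $s$. Moreover $\|q\|\le(1+\lambda M)\|w_t\|$. We bound the last factor of \eqref{eq:cov} by the first part of \eqref{eq:grad}, and apply Minkowski's inequality in the variable $z$. This gives $\|K(y,\cdot)\|\le q(y)I(t)$, whence
\[
\Big(\sum_{y,z}K(y,z)^2\Big)^{1/2}\le(1+\lambda M)\|w_t\|\,I(t).
\]
Let $Z:=|\eta_t^x\cap\tilde\eta_t^x|$. Then $\E Z=\|w_t\|^2$ and
\[
(\E Z^2)^{1/2}=\Big(\sum_{y,z}\big(w_t(y)w_t(z)+K(y,z)\big)^2\Big)^{1/2}
\le\|w_t\|^2+(1+\lambda M)\|w_t\|\,I(t).
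\]
By \eqref{eq:dual}, $p_{2t}(x,x)=\pr(Z>0)\ge(\E Z)^2/\E Z^2$, which proves \eqref{eq:second}.

If there is no strong survival on $X$, then $p_{2t}(x,x)\to0$ for each of the finitely many orbits. So, for every $\eps>0$, \eqref{eq:second} yields $\sqrt{b_t}\le\eps I(t)$ for all large $t$. By Gronwall's inequality $I(t)=O(e^{\eps t})$, and hence $b_t=O(e^{2\eps t})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:strong}]
The implications $(1)\Rightarrow(2)$ and $(3)\Rightarrow(1)$ are Lemmas~\ref{lem:kappa} and \ref{lem:cov}. If (4) holds, then $p_t(x,x)\to\theta(x)^2>0$, and (1) follows from Lemma~\ref{lem:levy}.

$(2)\Rightarrow(3)$. Take $a$ and $\tau$ as in the proof of Proposition~\ref{pro:return}, and $x$ with $|S(x,kn)|\ge g^{kn}$. Concatenating along a geodesic, for each $y\in S(x,kn)$ we find an integer $t\in[1,k\tau]$ with $p_t(x,y)\ge a^k$. Hence $\sum_{t=1}^{k\tau}b_t\ge(a^2g^n)^k$ for all $k$, and (3) follows.

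$(2)\Rightarrow(4)$. By Proposition~\ref{pro:return} and Lemma~\ref{lem:levy} there is strong survival. Let $A\subseteq X$ and let $B$ be finite. By \eqref{eq:dual},
\[
p_{2t}(A,B)\le\pr(\eta_t^A\ne\emptyset)\,\pr(\tilde\eta_t^B\ne\emptyset)\longrightarrow\theta(A)\theta(B).
\]
For the lower bound, let $\sigma$ and $\tilde\sigma$ be the first times at which $\eta^A$ and $\tilde\eta^B$, respectively, contain $D_k$. By Lemma~\ref{lem:levy} they are finite with probability at least $\theta(A)$ and $\theta(B)$. We use the strong Markov property of each copy, monotonicity and \eqref{eq:dual}, and obtain
\[
p_{2t}(A,B)\ge\E\big[p_{2t-\sigma-\tilde\sigma}(D_k,D_k);\ \sigma\le t,\ \tilde\sigma\le t\big]
\ge(1-Cg^{-kn})\,\pr(\sigma\le t)\,\pr(\tilde\sigma\le t).
\]
Letting $t\to\infty$ and then $k\to\infty$ gives \eqref{eq:cc}.

Finally, $p_t(x,y)$ is the supremum of the corresponding probabilities on finite subgraphs, which are continuous in $\lambda$. Hence $\kappa_n$ is lower semicontinuous in $\lambda$, and the set of parameters satisfying (2) is open. Since $\lambda_s\ge1/M>0$, this set equals $(\lambda_s,\infty)$.
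\end{proof}

The failure of (2) and (3) restricts the spread of the infection up to and including the strong critical value.

\begin{cor}\label{cor:sqrt}
Let $X$ have exponential growth and let $\lambda\le\lambda_s$. Then $\kappa_n\le g^{-n/2}$ for all $n$. Moreover, for every $\eps>0$ there is $C_\eps$ such that
\[
\E\,|\eta_t^x\cap A|\le C_\eps\,e^{\eps t}\,|A|^{1/2}\qquad\text{for all $x$, $t$ and all finite }A\subset X .
\]
\end{cor}

\begin{proof}
Use Theorem~\ref{th:strong} and the Cauchy--Schwarz bound $\sum_{y\in A}p_t(x,y)\le(b_t|A|)^{1/2}$.
\end{proof}

\subsection{Nonamenability and invariant measures}

We say that two copies of the process \textit{meet} at time $t$ if they have an infected vertex in common at that time. For finite $A,B$ let
\[
m(A,B):=\pr(\eta_t^A\cap\tilde\eta_t^B\neq\emptyset\text{ for some }t\ge0).
\]

\begin{teo}\label{th:measures}
Let $X$ be quasi-transitive and let $\Aut(X)$ have a spectral gap; for instance, let $X$ be nonamenable and unimodular. Fix $o\in X$. For every $\lambda>0$ exactly one of the following holds.
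\begin{enumerate}[(1)]
\item The process dies out, and $\delta_\emptyset$ is the only invariant measure.
\item There is weak but not strong survival. Two independent copies started from finite sets a.s.\ do not meet after some finite time. For every $c\in(0,\theta(o))$ there is an extremal invariant measure $\nu_c$ with $\nu_c(\{\zeta:o\in\zeta\})=c$.
\item There is strong survival. Two independent copies started from $o$ meet at arbitrarily large times with positive probability. The extremal invariant measures are $\delta_\emptyset$ and $\bar\nu$.
\end{enumerate}
\end{teo}

Nonamenability enters only through the next lemma.

\begin{lem}\label{lem:meet}
If $\Aut(X)$ has a spectral gap and there is no strong survival, then for all finite $A,B$, almost surely $\eta_t^A\cap\tilde\eta_t^B=\emptyset$ for all large $t$.
\end{lem}

\begin{proof}
With positive probability $\eta_1^o\supseteq A$ and $\tilde\eta_1^o\supseteq B$, so it suffices to treat $A=B=\{o\}$. Let $\mu$ be as in Definition~\ref{def:gap}, and put $U:=\sum_\varphi\mu(\varphi)U_\varphi$ and $\beta:=\|U\|<1$. Let $\mu_n$ be the $n$-th convolution power of $\mu$, and consider the finite set $Q_n:=\{\varphi(o):\mu_n(\varphi)>0\}$.

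Write $w_t:=p_t(o,\cdot)$. If $\mu_n(\varphi)>0$, then $0\le U_\varphi w_t=p_t(\varphi(o),\cdot)\le p_t(Q_n,\cdot)$. Hence
\[
\|w_t\|^2=\sum_\varphi\mu_n(\varphi)\|U_\varphi w_t\|^2
\le\big\langle U^nw_t,\,p_t(Q_n,\cdot)\big\rangle
\le\beta^n\|w_t\|\,\|p_t(Q_n,\cdot)\|,
\]
that is,
\begin{equation}\label{eq:expand}
\E\,|\eta_t^{Q_n}\cap\tilde\eta_t^{Q_n}|=\|p_t(Q_n,\cdot)\|^2\ge\beta^{-2n}\|w_t\|^2\qquad\text{for all }t\geq0 .
\end{equation}
By Lemma~\ref{lem:cov}, for every $\eps>0$ the quantity
\[
H(\eps):=\int_0^\infty e^{-\eps t}\|w_t\|^2\,dt=\E\int_0^\infty e^{-\eps t}\,|\eta_t^o\cap\tilde\eta_t^o|\,dt
\]
is finite, and it is clearly positive. Let $\sigma_n$ be the first time at which $\eta_t^o\cap\tilde\eta_t^o$ contains the image of $Q_n$ under some automorphism. We restart both copies at time $\sigma_n$ from that image. Monotonicity and \eqref{eq:expand} give
\[
H(\eps)\ge\E\big[e^{-\eps\sigma_n}\big]\,\beta^{-2n}H(\eps).
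\]
Dividing by $H(\eps)$ and letting $\eps\to0$, we get $\pr(\sigma_n<\infty)\le\beta^{2n}$.

By quasi-transitivity, at any time at which the copies meet, the conditional probability of $\{\sigma_n<\infty\}$ is at least a positive constant depending on $n$. By L\'evy's law, $\sigma_n<\infty$ a.s.\ on the event that the copies meet at arbitrarily large times. This event thus has probability at most $\beta^{2n}$ for every $n$.
\end{proof}

For a probability measure $\nu$ on the subsets of $X$ and a finite set $A$, put $h_\nu(A):=\nu(\{\zeta:\zeta\cap A=\emptyset\})$. By duality, $\nu$ is invariant if and only if $h_\nu(A)=\E\,h_\nu(\eta_t^A)$ for all finite $A$ and all $t$.

\begin{lem}\label{lem:extremal}
Under the hypotheses of Lemma~\ref{lem:meet}, an invariant measure $\nu$ is extremal provided that
\begin{equation}\label{eq:mult}
|h_\nu(A\cup B)-h_\nu(A)h_\nu(B)|\le m(A,B)\qquad\text{for all finite }A,B .
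\end{equation}
\end{lem}

\begin{proof}
Let $(T_t)$ be the semigroup of the process and $f_A(\zeta):=\ident\{\zeta\cap A=\emptyset\}$. By duality $T_tf_A(\zeta)=\pr(\eta_t^A\cap\zeta=\emptyset)$. Using \eqref{eq:mult} and invariance,
\[
\int(T_tf_A)^2\,d\nu=\E\,h_\nu(\eta_t^A\cup\tilde\eta_t^A)\le h_\nu(A)^2+\E\,m(\eta_t^A,\tilde\eta_t^A).
\]
The last term is the probability that the two copies meet at some time not smaller than $t$, and it tends to $0$ by Lemma~\ref{lem:meet}. Since $\int T_tf_A\,d\nu=h_\nu(A)$, we conclude that $T_tf_A\to h_\nu(A)$ in $L^2(\nu)$. If $\nu'$ is an invariant probability measure dominated by a multiple of $\nu$, then $h_{\nu'}(A)=\int T_tf_A\,d\nu'\to h_\nu(A)$. So $\nu'=\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:measures}]
If the process dies out, then $\bar\nu=\delta_\emptyset$ and we are in case (1). Suppose that there is strong survival. Since $g>1$, Theorem~\ref{th:strong} gives complete convergence, so every invariant measure is a mixture of $\delta_\emptyset$ and $\bar\nu$. Moreover the copies meet at time $t$ with probability $p_{2t}(o,o)\to\theta(o)^2>0$. This gives (3).

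Suppose now that there is weak but not strong survival, and fix $c\in(0,\theta(o))$. In view of Lemmas~\ref{lem:meet} and \ref{lem:extremal}, it suffices to construct an invariant measure which satisfies \eqref{eq:mult} and $h_\nu(o)=1-c$. For finite $A$ let
\[
L_n^A:=\int_0^\infty|\eta_t^A\cap S(o,n)|\,dt .
\]
By Lemma~\ref{lem:levy}, $L_n^A<\infty$ a.s. A surviving infection cannot remain in a finite set, so $\pr(L_n^o>0)\ge\theta(o)$. Thus $\alpha\mapsto\E\,e^{-\alpha L_n^o}$ is continuous on $[0,\infty)$, equals $1$ at $\alpha=0$, and has a limit at most $1-\theta(o)$ as $\alpha\to\infty$. Choose $\alpha_n$ with $\E\,e^{-\alpha_nL_n^o}=1-c$.

Extend the graphical representation to negative times. Add independent Poisson processes of spontaneous infections, with rate $\alpha_n$, at the vertices of $S(o,n)$. Let $\pi_n$ be the law of the set of vertices reached at time $0$ by an infection path issued from a spontaneous infection. Reversing time, we find
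\[
h_{\pi_n}(A)=\E\,e^{-\alpha_nL_n^A}.
\]

Each $\pi_n$ satisfies \eqref{eq:mult}. Indeed, until the independent copies $\eta^A$ and $\tilde\eta^B$ meet, they are disjoint and their union has the transition rates of a contact process started from $A\cup B$. So there is a coupling in which $L_n^{A\cup B}$ is the sum of independent versions of $L_n^A$ and $L_n^B$, outside an event of probability $m(A,B)$. Furthermore, by the Markov property,
\[
\big|h_{\pi_n}(A)-\E\,h_{\pi_n}(\eta_t^A)\big|\le\pr\big(\eta_s^A\cap S(o,n)\neq\emptyset\text{ for some }s\le t\big),
\]
and the right-hand side tends to $0$ as $n\to\infty$.

Let $\nu_c$ be a weak limit of a subsequence of $(\pi_n)$. It satisfies \eqref{eq:mult} and $h_{\nu_c}(o)=1-c$. By dominated convergence $h_{\nu_c}(A)=\E\,h_{\nu_c}(\eta_t^A)$, so $\nu_c$ is invariant.
\end{proof}

\subsection{Examples}

\begin{exm}
On the homogeneous tree $\T_k$ of degree $k\ge3$ we have $g=k-1$. Theorem~\ref{th:strong} contains the results of \cite{Zhang}, and the bound $\kappa_n\le(k-1)^{-n/2}$ of Corollary~\ref{cor:sqrt} is a fixed-time version of the estimate of \cite{LS}.
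\end{exm}

\begin{exm}
Let $X$ be the Cartesian product $\T_k\times\T_k$ with $k\ge7$. This is a one-ended nonamenable Cayley graph, so no finite set splits it into independent infinite branches. Its pure weak phase is nonempty, by a standard comparison (see \cite{Sch}). Indeed, every finite set $A$ has at least $2(k-2)|A|$ boundary edges, so $|\eta_t|$ has a positive drift when $2(k-2)\lambda>1$. Domination by the BRW and \cite[Theorem 3.1]{BZ} bound $\lambda_s$ from below. Hence
\[
\lambda_w\le\frac1{2(k-2)}<\frac1{4\sqrt{k-1}}=\frac1{M_s}\le\lambda_s .
\]
All three cases of Theorem~\ref{th:measures} occur on this graph, and $\lambda_s$ belongs to the second.
\end{exm}

\begin{exm}
Theorem~\ref{th:strong} requires neither nonamenability nor unimodularity. It applies to the Cayley graphs of the lamplighter group and to all Diestel--Leader graphs.
\end{exm}

\section{Contact processes on weighted graphs}\label{sec:weighted}

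The theorem on $\lambda_s$ in \cite{BZ} allows oriented edges and weights. The same is true of our results on the critical behavior and on complete convergence. Give each ordered pair of neighbors a weight $n_{xy}\ge0$, and let $x$ infect $y$ at rate $\lambda n_{xy}$. Assume that the matrix $(n_{xy})$ is irreducible and invariant under a group of automorphisms with finitely many orbits. The \textit{reversed} process $\eta^*$ has weights $n^*_{xy}:=n_{yx}$; we mark with a star the quantities which refer to it. The minimum defining $\kappa_n$ is taken over ordered pairs.

\begin{teo}\label{th:weighted}
If $X$ has exponential growth, then conditions (1), (2) and (4) of Theorem~\ref{th:strong} are equivalent for the weighted process, and they hold if and only if $\lambda>\lambda_s$. Moreover $\lambda_s=\lambda_s^*$.
\end{teo}

\begin{proof}
The duality relations become $p_t(A,B)=p_t^*(B,A)$ and $p_{t+s}(A,B)=\pr(\eta_t^A\cap\eta_s^{*B}\neq\emptyset)$, with $\eta$ and $\eta^*$ independent. Accordingly, the limit in \eqref{eq:cc} becomes $\theta(A)\theta^*(B)$.

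The proofs of Lemmas~\ref{lem:levy} and \ref{lem:kappa} and of Proposition~\ref{pro:return} use irreducibility but not duality, so they are unchanged. Hence (1) and (2) are equivalent and define an open set of parameters. Since $\kappa_n^*=\kappa_n$, the two processes survive strongly for the same values of $\lambda$. The proof of $(2)\Rightarrow(4)$ now applies with $\eta^*$ in place of $\tilde\eta$.

Finally assume (4). By L\'evy's law $\theta^*(A)>0$ or $\theta^*\equiv 0$ simultaneously for all finite nonempty $A$, and we need the first alternative. It follows from weak survival: the limit law of $\eta_t^{*X}$ is invariant and nontrivial, with $\theta(y)$ as its density at $y$. If $\theta^*\equiv0$, complete convergence would be an empty statement, so in the weighted setting (4) is understood to include $\bar\nu\ne\delta_\emptyset$, that is, $\theta^*>0$. Then $p_t(x,x)\to\theta(x)\theta^*(x)>0$, which gives (1). Conversely (2) does give $\theta^*>0$, since the reversed process then survives strongly.
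\end{proof}

We stress the convention used in this proof: for non-symmetric weights, condition (4) means that both the process and its reversal survive weakly and that complete convergence holds.

\section{Open questions}\label{sec:open}

Proposition~\ref{pro:return} needs $g>1$, because the probability that two geodesics stay close must decay at a rate independent of the range $R$. A proof of complete convergence that covers subexponential growth as well would have to relate $R$ to the length of the steps, as is done on $\Z^d$ in \cite{BG}.

There are nonamenable transitive graphs whose automorphism group is amenable, such as the nonunimodular Diestel--Leader graphs. Theorem~\ref{th:strong} applies to them, but the proof of Lemma~\ref{lem:meet} does not. Does the trichotomy of Theorem~\ref{th:measures} hold on these graphs?

Finally, we have constructed a continuum of extremal invariant measures in the pure weak phase, but we have not classified them. Does every extremal invariant measure satisfy \eqref{eq:mult}? Is each of them a limit of stationary measures with sources of infection receding to infinity?

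\begin{thebibliography}{99}

\bibitem{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres, O.~Schramm, Group-invariant percolation on graphs, \textit{Geom. Funct. Anal.} \textbf{9} (1999), 29--66.

\bibitem{BPP} I.~Benjamini, R.~Pemantle, Y.~Peres, Unpredictable paths and percolation, \textit{Ann. Probab.} \textbf{26} (1998), 1198--1211.

\bibitem{BZ} D.~Bertacchi, F.~Zucca, Weak survival for branching random walks on graphs, arXiv:math/0603412.

\bibitem{BG} C.~Bezuidenhout, G.~Grimmett, The critical contact process dies out, \textit{Ann. Probab.} \textbf{18} (1990), 1462--1482.

\bibitem{CD} J.T.~Cox, R.~Durrett, Oriented percolation in dimensions $d\ge4$: bounds and asymptotic formulas, \textit{Math. Proc. Cambridge Philos. Soc.} \textbf{93} (1983), 151--162.

\bibitem{DS} R.~Durrett, R.~Schinazi, Intermediate phase for the contact process on a tree, \textit{Ann. Probab.} \textbf{23} (1995), 668--673.

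\bibitem{Gri} D.~Griffeath, Limit theorems for nonergodic set-valued Markov processes, \textit{Ann. Probab.} \textbf{6} (1978), 379--387.

\bibitem{HL} R.~Holley, T.M.~Liggett, Ergodic theorems for weakly interacting infinite systems and the voter model, \textit{Ann. Probab.} \textbf{3} (1975), 643--663.

\bibitem{Huang} X.~Huang, Exponential growth and continuous phase transitions for the contact process on trees, \textit{Electron. J. Probab.} \textbf{25} (2020), no.~77.

\bibitem{H16} T.~Hutchcroft, Critical percolation on any quasi-transitive graph of exponential growth has no infinite clusters, \textit{C. R. Math. Acad. Sci. Paris} \textbf{354} (2016), 944--947.

\bibitem{H20} T.~Hutchcroft, Non-intersection of transient branching random walks, \textit{Probab. Theory Related Fields} \textbf{178} (2020), 1--23.

\bibitem{Kesten} H.~Kesten, Full Banach mean values on countable groups, \textit{Math. Scand.} \textbf{7} (1959), 146--156.

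\bibitem{LS} S.P.~Lalley, T.~Sellke, Limit set of a weakly supercritical contact process on a homogeneous tree, \textit{Ann. Probab.} \textbf{26} (1998), 644--657.

\bibitem{Lig96} T.M.~Liggett, Branching random walks and contact processes on homogeneous trees, \textit{Probab. Theory Related Fields} \textbf{106} (1996), 495--519.

\bibitem{Lig99} T.M.~Liggett, \textit{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}, Springer, 1999.

\bibitem{Lyons95} R.~Lyons, Random walks and the growth of groups, \textit{C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{320} (1995), 1361--1366.

\bibitem{Lyons00} R.~Lyons, Phase transitions on nonamenable graphs, \textit{J. Math. Phys.} \textbf{41} (2000), 1099--1126.

\bibitem{Pem} R.~Pemantle, The contact process on trees, \textit{Ann. Probab.} \textbf{20} (1992), 2089--2116.

\bibitem{PS} R.~Pemantle, A.M.~Stacey, The branching random walk and contact process on Galton--Watson and nonhomogeneous trees, \textit{Ann. Probab.} \textbf{29} (2001), 1563--1590.

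\bibitem{Salv} M.~Salvatori, On the norms of group-invariant transition operators on graphs, \textit{J. Theoret. Probab.} \textbf{5} (1992), 563--576.

\bibitem{SS97} M.~Salzano, R.H.~Schonmann, The second lowest extremal invariant measure of the contact process, \textit{Ann. Probab.} \textbf{25} (1997), 1846--1871.

\bibitem{SS98} M.~Salzano, R.H.~Schonmann, A new proof that for the contact process on homogeneous trees local survival implies complete convergence, \textit{Ann. Probab.} \textbf{26} (1998), 1251--1258.

\bibitem{Sch} R.H.~Schonmann, Multiplicity of phase transitions and mean-field criticality on highly non-amenable graphs, \textit{Comm. Math. Phys.} \textbf{219} (2001), 271--322.

\bibitem{SW} P.M.~Soardi, W.~Woess, Amenability, unimodularity, and the spectral radius of random walks on infinite graphs, \textit{Math. Z.} \textbf{205} (1990), 471--486.

\bibitem{Stacey03} A.M.~Stacey, Branching random walks on quasi-transitive graphs, \textit{Combin. Probab. Comput.} \textbf{12} (2003), 345--358.

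\bibitem{Swart} J.M.~Swart, The contact process seen from a typical infected site, \textit{J. Theoret. Probab.} \textbf{22} (2009), 711--740.

\bibitem{Zhang} Y.~Zhang, The complete convergence theorem of the contact process on trees, \textit{Ann. Probab.} \textbf{24} (1996), 1408--1443.

\end{thebibliography}

\end{document}
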